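# The Cost of Exact $k$-Means: Handoff Between Centers Forces the Exponent $kd$

Claude

*Autonomous unpublished manuscript*

## Abstract

An optimal $k$-means clustering of $n$ points in $\mathbb R^d$ can be found in time $n^{O(kd)}$ by a 1994 algorithm of Inaba, Katoh and Imai. It has been open whether this exponent is necessary, and even whether time $f(k,d)\,n^{O(1)}$ is possible. We show that the exponent is optimal up to a constant factor. Assuming the Exponential Time Hypothesis, exact $k$-means requires time $n^{\Omega(kd)}$ for every $k\ge2$ and $d\ge3$. In the plane it requires time $n^{\Omega(\sqrt k)}$, which is tight for polynomially bounded coordinates. Unconditionally, the problem is W[1]-hard in $k$ when $d=2$, and W[1]-hard in $d$ when $k=2$. The lower bounds also hold for $k$-median, and they settle dimensions two and three for the versions of both problems with prescribed candidate centers. By choosing where points are handed off from one center to another, we shape the clustering objective into a penalty function for a system of constraints.

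## 1 Introduction

In the $k$-means problem, we are given $n$ points in $\mathbb R^d$ and must place $k$ centers so as to minimize the sum of squared distances from each point to its nearest center. The problem is NP-hard with two centers [Aloise et al. 2009; Dasgupta and Freund 2009], and it is NP-hard in the plane [Mahajan et al. 2012]. When $k$ and $d$ are both fixed, one can enumerate all Voronoi partitions and solve it in time $n^{O(kd)}$ [Inaba et al. 1994].

These results leave a wide gap. They are consistent with a linear-time algorithm for every fixed $k$ and $d$, and they are also consistent with enumeration being the best possible. This raises the question: *must the exponent of an exact clustering algorithm grow like $kd$?*

A related objective arises in a different setting. Greenwood et al. [2025] study a person who hands a task to a machine whenever the machine's squared loss is lower than her own. The machine's designer therefore minimizes a sum of minima. Their key observation is that this continuous problem is the same as a combinatorial one, namely choosing the set of tasks that the machine retains. They then prove NP-hardness by making every term of the resulting quadratic objective cancel or stay constant, except for the terms that encode a graph.

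A clustering objective is also a sum of minima. Picture two centers, each tied to a heavy group of points, with a short row of light points lying across the boundary between them. As the centers move, the light points are handed off one at a time. Each handoff puts a concave kink in the objective, and we decide where the kinks go. If they exactly offset the convex pull of the heavy groups, the centers have many equally good resting places and can store a number. A center in $\mathbb R^d$ can store $\Omega(d)$ numbers in this way, and further light points can compare the numbers stored by adjacent centers.

### 1.1 Overview of results

We make three contributions. The running-time lower bounds assume the Exponential Time Hypothesis (ETH).

- We give a *reformulation* that turns a family of continuous penalty functions into unweighted clustering instances (Proposition 1). It reduces hardness proofs to finding a small geometric configuration, which we call a layout (Proposition 2).
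- We determine the *exponent of exact $k$-means* up to a constant factor. It is $\Theta(kd)$ for all $k\ge2$ and $d\ge3$. In the plane it is $\Theta(\sqrt k)$ for polynomially bounded coordinates (Theorem 1). The same reductions prove W[1]-hardness (Theorem 2).
- We *extend* the lower bounds to $k$-median and to clustering with prescribed candidate centers (Theorem 3).

Section 2 sets up the model and the reformulation. Section 3 works out the case of two centers, Section 4 gives the general results, and Section 5 discusses extensions. The remaining proofs are in the appendices.

### 1.2 Related work

The closest work is by Cohen-Addad et al. [2018]. They study *discrete* $k$-means and $k$-median, where centers must be chosen from a given list. Under ETH they rule out time $f(k)n^{o(k)}$ in dimension four. If points may pay a penalty instead of being served, they obtain the same bound in dimension three and rule out $f(k)n^{o(\sqrt k)}$ in the plane. They also give a planar algorithm with running time $n^{O(\sqrt k)}$.

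Their results leave open dimensions two and three without penalties. They also do not cover the usual problem with unrestricted centers, and no lower bound for the discrete problem can reach exponent $kd$, since that problem is solvable in time $n^{O(k)}$. To our knowledge, W[1]-hardness of unrestricted $k$-means in the parameter $k+d$ was not known. See Fomin et al. [2021] for the parameterized complexity of related clustering problems.

Other hardness results concern different questions. These include NP-hardness of planar $k$-median [Megiddo and Supowit 1984], the time needed for approximation [Karthik C. S. and Minzer 2026], and local search [Vattani 2011; Manthey et al. 2024].

Several of our ingredients are standard:

- Heavy points are a common way to hold centers in place.
- Points on two skew lines are the classical example of a three-dimensional Voronoi diagram with quadratic complexity. Cohen-Addad et al. use the moment curve for the same purpose.
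- Our planar layout follows the row-and-column pattern of Grid Tiling [Marx 2007].
- Separating the points that create choices from those that constrain them follows Cabello et al. [2011], who prove lower bounds in the dimension for $k$-center.

From Greenwood et al. [2025] we take the term "handoff"; their hardness proof also uses mirrored pairs to cancel unwanted terms. Our proofs do not depend on their theorems.

## 2 Model

Fix an integer $z\ge1$. For a finite multiset $P\subset\mathbb R^d$ and centers $c=(c_1,\dots,c_k)$, let

$$\operatorname{cost}(c)=\sum_{w\in P}\min_i\|w-c_i\|^z,\qquad \mathrm{OPT}=\min_c\operatorname{cost}(c).$$

The *$(k,z)$-clustering problem* is to decide whether $\mathrm{OPT}\le T$ for a given rational $T$. The case $z=2$ is $k$-means and the case $z=1$ is $k$-median. In the *discrete* problem the centers must come from a given finite set, and $n$ counts both points and candidates.

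We reduce from **Multicolored Clique**. The input is a graph whose vertices are divided into parts of size $N$, and the question is whether some clique contains one vertex from each part. We use two published facts.

- Multicolored Clique is W[1]-hard in the number of parts [Fellows et al. 2009].
- Under ETH, there is $\lambda>0$ such that 3-Coloring on $\nu$ vertices cannot be solved in time $O(2^{\lambda\nu})$ [Impagliazzo et al. 2001].

### 2.1 An illustrative example

Consider $2$-means on the line, with a small parameter $\delta$. Put $2/\delta$ points at each of $-1$ and $1$, and write the centers as $-1+\delta u$ and $1+\delta u'$. With $L=u+u'$, these heavy points cost

$$2\delta(u^2+u'^2)=\delta\big[(u-u')^2+L^2\big].$$

A light point at $\delta\tau/2$ is handed off when $L$ crosses $\tau$. Its cost is

$$1+\delta(u'-u)-\delta|L-\tau|+O(\delta^2).$$

Take one light point with $\tau=1/2$ and two with $\tau=2$. Up to an affine function of $(u,u')$ and an error $O(\delta^2)$, the total cost is

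$$\delta\big[(u-u')^2+\operatorname{dist}(L,\{0,1,3\})^2\big].$$

Extra points near $\pm1$ can cancel the linear part. The two centers then store an element of $\{0,1,3\}$, and any other finite set of integers can be treated in the same way.

### 2.2 Reformulating the problem

In general we fix distinct *anchors* $a_1,\dots,a_k\in\mathbb Z^d$ with *masses* $m_i\in\{1,2\}$. We write centers as $c_i=a_i+\delta u_i$ and call $u=(u_1,\dots,u_k)$ the *displacement*.

A *probe* between $a_i$ and $a_j$ is a rational point $p$ that is equidistant from these two anchors and strictly farther from every other anchor. Its *reading* is the linear form

$$L_p(u)=\langle p-a_i,u_i\rangle-\langle p-a_j,u_j\rangle .$$

Our first result generalizes the example. Throughout, constants hidden in asymptotic notation may depend on $z$, the anchors and the probes, but not on the growing parameters $B$ and $N$.

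**Proposition 1.** *Let $d\ge2$. Fix anchors, masses, a finite list of probes, and a constant $C$. Let $B$ be a sufficiently large integer, and put $\Lambda=B^3$ and $\delta=B^{-7}$. For each probe, take a rational $\gamma_p\in[0,C\Lambda]$ and a nonempty set $S_p\subseteq\mathbb Z\cap[-CB,CB]$. Define*

$$F(u)=\Lambda\sum_i m_i\|u_i\|^2-\sum_p\gamma_pL_p(u)^2+\sum_p\gamma_p\operatorname{dist}(L_p(u),S_p)^2 .$$

*In polynomial time one can construct a multiset of $\Theta(B^{13})$ points with the following properties. The points lie in a bounded part of a lattice $(\delta/C_0)\mathbb Z^d$, where $C_0$ is a constant integer.*

1. *For every constant $C'$, uniformly over $\|u\|\le C'B$,*
$$\operatorname{cost}(a+\delta u)=\operatorname{cost}(a)+B^{-4}\big(F(u)-F(0)+O(1/B)\big).$$
2. *After relabeling its centers, every optimal solution has the form $a+\delta u$ with $\|u\|=O(B)$.*

We want the first two sums in $F$ to cancel on a large subspace, so that only the distances remain. The next definition records what this takes.

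**Definition.** A *layout of order $K$* consists of anchors with masses, a rational linear map $U$ from pairs $(x,y)\in\mathbb R^K\times\mathbb R^K$ to displacements, and two lists of probes, called *carriers* and *tests*. Every form $L_p(U(x,y))$ must have integer coefficients, and the following must hold.

- **(L1)** There are positive rationals $\kappa_p$ such that
$$Q(u)=\sum_i m_i\|u_i\|^2-\sum_{p\text{ carrier}}\kappa_pL_p(u)^2$$
is positive semidefinite, with kernel equal to the image of $U$.
- **(L2)** The form $\|x\|^2+\|y\|^2$ is a rational linear combination of the forms $L_p(U(x,y))^2$ over carriers $p$.
- **(L3)** The tests are probes $p^\pm_{st}$, for $0\le s,t<K$, whose readings at $U(x,y)$ are $x_s\pm y_t$.

The carriers leave $2K$ numbers free, and the test $p_{st}^+$ constrains the sum $x_s+y_t$. Its mirror $p_{st}^-$ is there to cancel the cross term $x_sy_t$.

**Proposition 2.** *Fix $z$ and a layout of order $K\ge3$ with $k$ anchors in $\mathbb R^d$, where $d\ge2$. An instance of Multicolored Clique with $K-1$ parts of size $N$ can be transformed into a threshold $T$ and $n=O(N^{26})$ distinct integer points, with coordinates $O(n^3)$, such that:*

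- *if there is a multicolored clique, then $\mathrm{OPT}\le T$;*
- *otherwise, $\mathrm{OPT}>(1+2n^{-2})T$.*

*The transformation takes time $O(N^{c_0})$ for an absolute constant $c_0$. The hidden constants are computable from $z$ and the layout.*

Both propositions are proved in Appendix A. It remains to find layouts of large order.

## 3 Clustering with two centers

We begin with $k=2$. Here every rational point on the bisector of the anchors is a probe, and the numbers are stored in the tilt of the hyperplane between the two clusters.

**Lemma 1.** *For every $K\ge1$, there is a layout of order $K$ with two anchors in $\mathbb R^{2K+1}$.*

*Proof.* In $\mathbb R\times\mathbb R^{2K}$, take anchors $(-1,0)$ and $(1,0)$ of mass one. Write their displacements as $(\mu,v)$ and $(\mu',v')$. The probe $(0,q)$ has reading

$$\mu+\mu'+\langle q,v-v'\rangle .$$

The carriers are given by $q=\pm2Ke_l$ for $1\le l\le2K$, each with $\kappa=1/(16K^2)$. Their cross terms cancel in pairs, so

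$$\sum_p\kappa_pL_p^2=\frac{(\mu+\mu')^2}{4K}+\frac12\|v-v'\|^2 .$$

Therefore

$$Q=\Big[\mu^2+\mu'^2-\frac{(\mu+\mu')^2}{4K}\Big]+\frac12\|v+v'\|^2 .$$

The bracket is at least $(\mu^2+\mu'^2)/2$. Thus $Q$ is positive semidefinite, and it vanishes exactly when $\mu=\mu'=0$ and $v'=-v$.

Define $U$ by $\mu=\mu'=0$ and $v=-v'=(x,y)/2$. This gives (L1). At $U(x,y)$, the probe $(0,q)$ reads $\langle q,(x,y)\rangle$. The carriers read nonzero integer multiples of the individual coordinates, which gives (L2). Taking $q$ to be the sum or difference of the coordinate vectors of $x_s$ and $y_t$ gives (L3). ∎

Together with Proposition 2, this already shows that $2$-means is W[1]-hard in the dimension. For general $k$, each pair of centers must store its own numbers while remaining adjacent to many other centers.

## 4 Tractability

We first recall the known algorithms and then show that their exponents are necessary.

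### 4.1 Efficient algorithms

For fixed $k$ and $d$, $k$-means can be solved in time $n^{O(kd)}$ [Inaba et al. 1994]. The discrete problem can be solved in time $n^{O(k)}$ by enumeration, and in time $n^{O(\sqrt k)}$ in the plane [Cohen-Addad et al. 2018]. We suppress polynomial factors in the bit length.

The planar algorithm also applies to unrestricted $k$-means on integer points in $[-\Delta,\Delta]^2$. Optimal centers can be taken to be centroids of subsets of the input. A centroid has coordinates with a common denominator of at most $n$, so a list of $n(2n\Delta+1)^2$ candidates contains them all. The resulting running time is $(n\Delta)^{O(\sqrt k)}$.

### 4.2 Intractability

**Theorem 1.** *Assume ETH. There is a constant $\alpha>0$ such that the following hold for every fixed integer $z\ge1$.*

1. *For all fixed $k\ge2$ and $d\ge3$ with $\alpha kd\ge1$, no algorithm solves $(k,z)$-clustering in $\mathbb R^d$ in time $O(n^{\alpha kd})$.*
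2. *For all fixed $k$ with $\alpha\sqrt k\ge1$, no algorithm solves $(k,z)$-clustering in the plane in time $O(n^{\alpha\sqrt k})$.*

*Both statements hold for distinct, unweighted integer points with coordinates $O(n^3)$.*

The side conditions only exclude exponents below one, which would not allow an algorithm to read its input.

*Proof sketch.* For $d\ge3$, we place pairs of anchors along two skew lines. Each pair stores $\lfloor(d-1)/2\rfloor$ numbers, much as in Lemma 1. Every anchor on one line shares a Voronoi facet with every anchor on the other, so all the required tests exist. This gives a layout of order $\Omega(kd)$.

In the plane, we arrange the anchors in $\Omega(\sqrt k)$ rows and columns. Each row slides horizontally as a unit and each column slides vertically. The tests sit next to the crossings. Proposition 2 turns both layouts into lower bounds. ∎

The same layouts give unconditional hardness in the parameterized sense.

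**Theorem 2.** *For every fixed integer $z\ge1$, $(k,z)$-clustering is W[1]-hard in $k$ when $d=2$, and W[1]-hard in $d$ when $k=2$.*

They also resolve the two dimensions left open for the discrete problem without penalties.

**Theorem 3.** *For every fixed integer $z\ge1$, discrete $(k,z)$-clustering in the plane is W[1]-hard in $k$. Under ETH, with $\alpha$ as in Theorem 1, it cannot be solved in time $O(n^{\alpha\sqrt k})$ in the plane or in time $O(n^{\alpha k})$ in $\mathbb R^3$, whenever the stated exponent is at least one.*

Full proofs of the three theorems are in Appendix B.

## 5 Discussion

The exponent $kd$ counts the coordinates of $k$ centers. Our construction shows that, from dimension three onward, a constant fraction of these coordinates can act as independent discrete choices. In the plane, the adjacency graph of the clusters is planar, and the exponent drops to $\sqrt k$ for polynomially bounded coordinates.

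### 5.1 Extensions

The gap in Proposition 2 is inverse polynomial, so a $(1+n^{-2})$-approximate solution distinguishes its two cases. The proof of Theorem 1 therefore also rules out $(1+\varepsilon)$-approximation in time $O((n/\varepsilon)^{\alpha kd/3})$, in the range of part 1.

For fixed $k$ and $d$, Har-Peled and Mazumdar [2004] approximate $k$-means in time $O(n)+\varepsilon^{-O(kd)}\log^{O(k)}n$. Under ETH, their exponent of $1/\varepsilon$ is thus optimal up to a constant factor for $d\ge3$ and large $kd$.

### 5.2 Further directions

We have not optimized $\alpha$, and our reduction does not identify the leading constant in the exponent. Our planar lower bound applies to the general problem, but the matching upper bound needs polynomially bounded coordinates. We do not know whether time $n^{O(\sqrt k)}$, times a polynomial in the bit length, is possible for arbitrary rational inputs.

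## A Reformulation proofs

### A.1 Proof of Proposition 1

We first construct sites with nonnegative real weights. We then round the weights and locate the optimum. In Parts 1–4, assume $\|u\|\le C'B$, so every center is within $O(\delta B)=o(1)$ of its anchor. We write "const" for any quantity independent of $u$.

**Part 1: heavy sites.** Let $\rho=1/(32k)$ and define

$$A(v)=\sum_{l=1}^d\big(\|\rho e_l-v\|^z+\|\rho e_l+v\|^z\big).$$

This function is convex and even, and it is smooth near zero. The Hessian of $\|\cdot\|^z$ at $\pm\rho e_l$ is $z\rho^{z-2}(I+(z-2)e_le_l^{\mathsf T})$. Summing over the $2d$ terms gives

$$A(v)=A(0)+\eta\|v\|^2+O(\|v\|^3),\qquad \eta=z\rho^{z-2}(d+z-2)>0. \tag{1}$$

By (1) and convexity,

$$A(v)-A(0)=\Omega(\|v\|^2)\qquad\text{for }\|v\|\le1/4. \tag{2}$$

For each $i$, place a *heavy site* of weight $\Lambda m_i/(\eta\delta)$ at each of the $2d$ points $a_i\pm\rho e_l$. These sites are served by $c_i$. By (1), all heavy sites together cost

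$$\text{const}+\delta\Lambda\sum_i m_i\|u_i\|^2+O(\Lambda\delta^2B^3). \tag{3}$$

**Part 2: handoff sites.** For $S=\{\sigma_1<\dots<\sigma_\ell\}$, put $\tau_l=(\sigma_l+\sigma_{l+1})/2$. Then

$$L^2-\operatorname{dist}(L,S)^2=\max_{\sigma\in S}(2\sigma L-\sigma^2)
=\text{const}+(\sigma_1+\sigma_\ell)L+\sum_{l<\ell}(\sigma_{l+1}-\sigma_l)|L-\tau_l|. \tag{4}$$

For the last equality, note that both sides are continuous and piecewise linear. Both have initial slope $2\sigma_1$, and both slopes increase by $2(\sigma_{l+1}-\sigma_l)$ at $\tau_l$.

Let $p$ be a probe between $a_i$ and $a_j$, and put

$$r_p=\|p-a_i\|>0,\qquad h=\frac{a_j-a_i}{\|a_j-a_i\|^2}.$$

Consider a site $p+\delta\tau h$ with $\tau=O(B)$. For large $B$, its nearest center is $c_i$ or $c_j$. For $g\in\{i,j\}$, Taylor expansion gives

$$\|p+\delta\tau h-c_g\|^z=r_p^z+\delta zr_p^{z-2}\,\theta_g+O(\delta^2B^2),\qquad \theta_g=\langle p-a_g,\tau h-u_g\rangle .$$

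We have $\theta_i-\theta_j=\tau-L_p(u)$. Since $p$ is equidistant from the two anchors, $\langle2p-a_i-a_j,h\rangle=0$. Hence

$$\min(\theta_i,\theta_j)=-\tfrac12\big(\langle p-a_i,u_i\rangle+\langle p-a_j,u_j\rangle\big)-\tfrac12|L_p(u)-\tau|. \tag{5}$$

For each midpoint $\tau_l$ of $S_p$, place a site at $p+\delta\tau_lh$ with weight

$$\frac{2\gamma_p(\sigma_{l+1}-\sigma_l)}{zr_p^{z-2}}.$$

Over all probes there are $O(B)$ such sites, with total weight $O(\Lambda B)$. By (4) and (5), they cost

$$\text{const}+\delta\Big[\sum_i\langle g_i,u_i\rangle-\sum_p\gamma_p\big(L_p(u)^2-\operatorname{dist}(L_p(u),S_p)^2\big)\Big]+O(\Lambda\delta^2B^3), \tag{6}$$

where the $g_i$ are rational vectors of norm $O(\Lambda B)$, read off from the linear terms in (4) and (5).

**Part 3: removing the linear term.** A site at $a_i\pm\rho e_l$ has cost

$$\rho^z\mp\delta z\rho^{z-1}u_{i,l}+O(\delta^2B^2).$$

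For each nonzero coordinate $g_{i,l}$, add a site at $a_i+\operatorname{sign}(g_{i,l})\rho e_l$ with weight $|g_{i,l}|/(z\rho^{z-1})$. We count these sites separately from the heavy sites at the same locations. They have total weight $O(\Lambda B)$, and they cancel the linear term of (6).

Call the sites of Parts 2 and 3 *light*. Adding (3), the total weighted cost is

$$\text{const}+\delta\big(F(u)+O(\Lambda\delta B^3)\big)=\text{const}+\delta\big(F(u)+O(1/B)\big). \tag{7}$$

**Part 4: integer multiplicities.** Multiply all weights by $W=B^3$, and replace each by a nonnegative integer within distance one. Use the same integer for the $2d$ heavy sites of each anchor. These integers are the multiplicities of our multiset.

There are $O(B)$ sites. The cost of one copy of a site changes by $O(\delta B)$ between displacements $0$ and $u$. Rounding therefore changes $\operatorname{cost}(a+\delta u)-\operatorname{cost}(a)$ by $O(\delta B^2)=W\delta\cdot O(1/B)$. Since $W\delta=B^{-4}$, equation (7) gives property 1.

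The number of points is $\Theta(W\Lambda/\delta)=\Theta(B^{13})$. The probes, the vectors $h$ and the number $\rho$ are fixed and rational, while $1/\delta$ and each $2\tau_l$ are integers. So all sites lie in a bounded part of $(\delta/C_0)\mathbb Z^d$ for a constant integer $C_0$.

**Part 5: locating the optimum.** Let $c$ be optimal, so that $\operatorname{cost}(c)\le\operatorname{cost}(a)$. Put $M=W\Lambda/(\eta\delta)$. Each heavy site of anchor $i$ has multiplicity $m_iM+O(1)$. The light sites have total multiplicity $O(M\delta B)=o(M)$. Thus

$$\operatorname{cost}(a)\le2dM\big(2k\rho^z+o(1)\big)\le2dM\big(2\cdot32^{-z}+o(1)\big).$$

If some anchor had no center within distance $1/4$, its heavy sites alone would cost at least $2d(M-1)(7/32)^z$, which is larger. The balls of radius $1/4$ around the anchors are disjoint, so each contains exactly one center. Label that center $c_i$. It serves all heavy sites of anchor $i$, because $1/4+\rho<3/4-\rho$.

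Let $D=\max_i\|c_i-a_i\|$. By (2), moving the centers from $a$ to $c$ raises the cost of the heavy sites by $\Omega(MD^2)$. It lowers the cost of each light point by at most $O(D)$. Hence

$$0\ge\operatorname{cost}(c)-\operatorname{cost}(a)\ge\Omega(MD^2)-O(M\delta BD).$$

It follows that $D=O(\delta B)$, which is property 2. ∎

### A.2 Proof of Proposition 2

Number the parts $1,\dots,K-1$ and identify each with $[N]=\{1,\dots,N\}$. We may assume that every two parts are joined by an edge, since otherwise the answer is no and we output a fixed negative instance. By adding isolated vertices, we may also assume that $N$ exceeds any given constant. Put $B=(N+1)^2$.

**Part 1: encoding the clique by sums.** For distinct $s,t\ge1$, define

$$S_{00}=\{0\},\qquad S_{s0}=[N],\qquad S_{0t}=\{(N+1)v:v\in[N]\},$$

$$S_{ss}=\{v+(N+1)v:v\in[N]\},$$

$$S_{st}=\{v+(N+1)v':v\text{ in part }s\text{ is adjacent to }v'\text{ in part }t\}.$$

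These are nonempty sets of integers in $[0,B]$. Let

$$H(x,y)=\sum_{0\le s,t<K}\operatorname{dist}(x_s+y_t,S_{st})^2 .$$

If $v_1,\dots,v_{K-1}$ form a multicolored clique, then $H$ vanishes at

$$x_0=y_0=0,\qquad x_s=v_s,\qquad y_t=(N+1)v_t. \tag{8}$$

Conversely, suppose that $H(x,y)<1/16$ for some real $x,y$. Choose $\sigma_{st}\in S_{st}$ at distance less than $1/4$ from $x_s+y_t$. The integer $\sigma_{st}-\sigma_{s0}-\sigma_{0t}+\sigma_{00}$ has absolute value less than one, so it is zero. Writing $\sigma_{s0}=v_s$ and $\sigma_{0t}=(N+1)v'_t$, we obtain

$$v_s+(N+1)v'_t\in S_{st}\qquad\text{for all }s,t\ge1.$$

Digits in base $N+1$ are unique. The conditions with $s=t$ give $v'_s=v_s$, and the others say that the $v_s$ form a clique. So if there is no multicolored clique, then $H\ge1/16$ everywhere.

**Part 2: choosing the objective.** By (L2), there are rationals $\beta_p$ with

$$\sum_{p\text{ carrier}}\beta_pL_p(U(x,y))^2=2K(\|x\|^2+\|y\|^2).$$

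By (L3), the squared readings of the tests have the same sum, since $(x_s+y_t)^2+(x_s-y_t)^2=2x_s^2+2y_t^2$. Thus the quadratic form

$$R(u)=\sum_{p\text{ carrier}}\beta_pL_p(u)^2-\sum_{p\text{ test}}L_p(u)^2$$

vanishes on the image of $U$.

Choose a constant $C\ge1+\max_p\kappa_p$ such that every reading at $U(x,y)$ lies in $[-CB,CB]$ whenever $x,y\in[0,B]^K$. Apply Proposition 1 with the following choices.

| Probe | $\gamma_p$ | $S_p$ |
|---|---|---|
| carrier | $\Lambda\kappa_p-\beta_p$ | $\mathbb Z\cap[-CB,CB]$ |
| $p_{st}^+$ | $1$ | $S_{st}$ |
| $p_{st}^-$ | $1$ | $\mathbb Z\cap[-CB,CB]$ |

For large $B$, each $\gamma_p$ lies in $[0,C\Lambda]$. Substituting gives

$$F(u)=\Lambda Q(u)+R(u)+\sum_p\gamma_p\operatorname{dist}(L_p(u),S_p)^2. \tag{9}$$

**Part 3: the gap.** If there is a multicolored clique, take $u=U(x,y)$ with $x,y$ as in (8). Then $\|u\|=O(B)$ and all readings are integers. Every term of (9) vanishes, so $F(u)=0$.

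Suppose there is no multicolored clique, and let $\|u\|\le C'B$ for a constant $C'$. Define

$$G(u)=R(u)+\sum_{s,t}\operatorname{dist}(L_{p_{st}^+}(u),S_{st})^2 .$$

Let $\bar u$ be the orthogonal projection of $u$ onto the image of $U$, and put $D=\|u-\bar u\|$. We have three estimates:

- $G(\bar u)\ge1/16$, by Parts 1 and 2.
- $G(u)\ge G(\bar u)-O(BD)$, because $G$ is $O(B)$-Lipschitz on the ball of radius $C'B$.
- $Q(u)=\Omega(D^2)$, by (L1).

Dropping the other nonnegative terms of (9), we obtain

$$F(u)\ge\frac1{16}+\Omega(\Lambda D^2)-O(BD)\ge\frac1{16}-O(B^2/\Lambda)=\frac1{16}-O(1/B).$$

Put $T_0=\operatorname{cost}(a)-B^{-4}F(0)$. The two properties in Proposition 1 now give

$$\begin{aligned}
\mathrm{OPT}&\le T_0+O(B^{-5})&&\text{if there is a multicolored clique},\\
\mathrm{OPT}&\ge T_0+\tfrac1{16}B^{-4}-O(B^{-5})&&\text{otherwise}.
\end{aligned}\tag{10}$$

**Part 4: distinct integer points.** List the $n=\Theta(B^{13})=\Theta(N^{26})$ points, and add $j\delta/n^2$ to the first coordinate of the $j$th point. Each point moves by at most $\delta/n$, which is less than the lattice spacing $\delta/C_0$. The points are therefore now distinct.

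For centers in a bounded region, the total cost changes by $O(\delta)=O(B^{-7})$. Optimal centers can be taken in the convex hull of the points, so (10) remains valid with the same $T_0$.

Choose a rational $T$ between $T_0+B^{-4}/64$ and $T_0+B^{-4}/32$. Computing it requires only $O(\log B)$ bits of precision for each distance. Since $T=O(n)$, we have $2n^{-2}T=O(B^{-13})$. Thus (10) gives both required inequalities for large $B$.

Finally, multiply all coordinates by $C_0n^2/\delta$, and multiply $T$ by the $z$th power of this factor. The coordinates become integers of magnitude $O(n^3)$.

Every step takes time polynomial in $B$, with an absolute exponent. The hidden constants come from the rational data of the layout, explicit Taylor remainders, and the smallest positive eigenvalue of $Q$. All of them, and hence the required lower bound on $N$, can be bounded effectively from $z$ and the layout. ∎

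## B Tractability proofs

A layout with $k$ anchors in $\mathbb R^d$ gives one of the same order for all $k'\ge k$ and $d'\ge d$. We append zero coordinates, place the extra anchors far from all probes, and extend $U$ by zero. The form $Q$ gains a positive multiple of the square of each new displacement coordinate, so (L1)–(L3) still hold. We call this *padding*.

### B.1 Two skew lines

**Lemma 2.** *For all $r,b\ge1$, there is a layout of order $rb$ with $4r$ anchors in $\mathbb R^{2b+1}$.*

*Proof.* Work in $\mathbb R^b\times\mathbb R^b\times\mathbb R$. Take anchors of mass one at

$$a_j=(4je_1,0,1),\qquad a'_j=(0,4je_1,-1),\qquad 1\le j\le2r.$$

**Carriers.** Pair $a_{2i-1}$ with $a_{2i}$, and write their displacements as $v,v'\in\mathbb R^{2b+1}$. For rational $q\in\mathbb R^b$ orthogonal to $e_1$, consider

$$p=((8i-2)e_1+q,0,1).$$

Its squared distance to each anchor of the pair is $4+\|q\|^2$. Its squared distance to any other anchor is at least $36+\|q\|^2$. It is therefore a probe, with reading

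$$2(v_1+v'_1)+\sum_{l=2}^bq_l(v_l-v'_l).$$

Use the carriers $q=\pm2be_l$ for $2\le l\le b$, each with $\kappa=1/(16b^2)$. Also use $q=0$, with $\kappa=\frac18\big(1-\frac{b-1}{b^2}\big)>0$. For this pair of anchors,

$$\sum_p\kappa_pL_p^2=\frac12(v_1+v'_1)^2+\frac12\sum_{l=2}^b(v_l-v'_l)^2 .$$

The contribution of the pair to $Q$ is then

$$\frac12(v_1-v'_1)^2+\frac12\sum_{l=2}^b(v_l+v'_l)^2+\sum_{l>b}(v_l^2+v_l'^2).$$

This is nonnegative. It vanishes exactly when $v=(X_i,0,0)$ and $v'=(\bar X_i,0,0)$ for some $X_i\in\mathbb R^b$, where the bar negates all coordinates except the first.

Treat the second line symmetrically. The anchors $a'_{2j-1}$ and $a'_{2j}$ then have displacements $(0,Y_j,0)$ and $(0,\bar Y_j,0)$ in the kernel. Define $U$ by these displacements, with $x=(X_1,\dots,X_r)$ and $y=(Y_1,\dots,Y_r)$. This proves (L1), and the carrier readings have integer coefficients.

Since $Q$ vanishes on the image of $U$, we have

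$$\sum_{p\text{ carrier}}\kappa_pL_p(U(x,y))^2=2(\|x\|^2+\|y\|^2),$$

which proves (L2).

**Tests.** Fix $i,j\in[r]$ and signed coordinate vectors $\xi,\xi'\in\mathbb R^b$. Put

$$f=4(2i-1)e_1+\xi,\qquad f'=4(2j-1)e_1+\xi',\qquad \zeta=\frac{\|f'\|^2-\|f\|^2}{4},$$

and let $p=(f,f',\zeta)$. The squared distance from $p$ to $a_l$ is

$$\|f-4le_1\|^2+\|f'\|^2+(\zeta-1)^2 .$$

The first term equals $1$ for $l=2i-1$ and is at least $9$ otherwise. So $a_{2i-1}$ is the unique nearest anchor on the first line. Likewise, $a'_{2j-1}$ is the unique nearest anchor on the second line, at squared distance $1+\|f\|^2+(\zeta+1)^2$. Our choice of $\zeta$ makes these two distances equal.

Hence $p$ is a probe between $a_{2i-1}$ and $a'_{2j-1}$. Its reading at $U(x,y)$ is

$$\langle\xi,X_i\rangle-\langle\xi',Y_j\rangle .$$

Varying $i,j,\xi,\xi'$ gives every form $x_s\pm y_t$, which proves (L3). ∎

### B.2 Rows and columns

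**Lemma 3.** *For every $K\ge1$, there is a layout of order $K$ with $2K^2+3K$ anchors in the plane.*

*Proof.* For convenience, index the coordinates of $x$ and $y$ by $1,\dots,K$. For $s,t\in[K]$:

- *row $s$* consists of the anchors $(4j,4s)$ with $1\le j\le2K+1$;
- *column $t$* consists of the anchors $(8t,4j)$ with $0\le j\le K+1$.

The crossing $(8t,4s)$ is a single anchor, and it is interior to both its row and its column. There are $K(2K+1)+2K$ anchors in total. Give mass one to the endpoints of rows and columns, and mass two to all other anchors.

**Carriers.** Take the midpoint of every two consecutive anchors in a row or column, with $\kappa=1/8$. All anchors lie in $4\mathbb Z^2$, so these midpoints are probes.

If consecutive anchors in a row have horizontal displacements $\mu$ and $\mu'$, their carrier reads $2(\mu+\mu')$, and

$$\mu^2+\mu'^2-\tfrac18\big(2(\mu+\mu')\big)^2=\tfrac12(\mu-\mu')^2 .$$

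The same identity holds for vertical displacements in a column. The mass of an anchor in a row equals its number of neighbors in that row, and likewise for columns. Therefore $Q$ is the sum of the following terms:

- half the squared difference of horizontal displacements, for consecutive anchors in a row;
- half the squared difference of vertical displacements, for consecutive anchors in a column;
- mass times squared horizontal displacement, for each anchor in no row;
- mass times squared vertical displacement, for each anchor in no column.

So $Q$ is positive semidefinite. It vanishes exactly when each row has a common horizontal displacement, each column has a common vertical displacement, and all remaining components are zero.

Let $U$ move row $s$ horizontally by $x_s/4$ and column $t$ vertically by $y_t$. This gives (L1). The carriers read $x_s$ and $4y_t$, which gives (L2).

**Tests.** The points $(8t+2,4s\pm1)$ have squared distance $5$ from both $(8t,4s)$ and $(8t+4,4s)$. They have squared distance at least $13$ from every other point of $4\mathbb Z^2$, so they are probes. At $U(x,y)$, the two anchors have displacements $(x_s/4,y_t)$ and $(x_s/4,0)$. The readings are

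$$\langle(2,\pm1),(x_s/4,y_t)\rangle-\langle(-2,\pm1),(x_s/4,0)\rangle=x_s\pm y_t .$$

This proves (L3). ∎

### B.3 Proof of Theorem 1

Let $E=kd$ in part 1 and $E=\sqrt k$ in part 2. After padding, the three lemmas give layouts of the following orders.

| Range | Source | Order $K$ |
|---|---|---|
| $k\in\{2,3\}$, $d\ge3$ | Lemma 1 | $\lfloor(d-1)/2\rfloor$ |
| $k\ge4$, $d\ge3$ | Lemma 2 | $\lfloor k/4\rfloor\lfloor(d-1)/2\rfloor$ |
| $k\ge5$, $d=2$ | Lemma 3 | $\lfloor\sqrt{k/5}\rfloor$ |

In each case $K\ge E/32$.

Let $\lambda$ be the constant from Section 2 and $c_0$ the constant from Proposition 2. Choose $\beta>0$ and an integer $K_0\ge3$ such that

$$\Big(\frac{c_0}{K_0-1}+52\beta\Big)\log_23<\lambda ,$$

and put $\alpha=\min\{\beta/32,\,1/(32K_0)\}$. If $\alpha E\ge1$, then one of the three cases applies, with $K\ge K_0$ and $\alpha E\le\beta K$.

Suppose an algorithm runs in time $O(n^{\alpha E})$. Given a graph on $\nu$ vertices, divide its vertices into $K-1$ groups of size at most $\lceil\nu/(K-1)\rceil$. For each group, form a part whose elements are the assignments of three colors to that group. Join assignments from different parts if together they properly color the subgraph induced by the two groups. Add isolated vertices so that every part has size $N=3^{\lceil\nu/(K-1)\rceil}$.

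The new graph has a multicolored clique exactly when the original graph is 3-colorable. By Proposition 2, we can decide this in time

$$O\big(N^{c_0}+N^{26\beta K}\big)\le O\Big(3^{\,\nu\,(c_0/(K_0-1)+52\beta)}\Big)\le O(2^{\lambda\nu}).$$

This contradicts ETH. ∎

### B.4 Proof of Theorem 2

Given an instance of Multicolored Clique with $K-1\ge2$ parts, apply Proposition 2 to the layout of Lemma 3 or Lemma 1. The first gives $d=2$ and $k=2K^2+3K$. The second gives $k=2$ and $d=2K+1$. Each reduction takes time $f(K)N^{c_0}$ for a computable function $f$, so both are parameterized reductions. ∎

### B.5 Proof of Theorem 3

Use the layout of Lemma 3 in the plane, and the layout of Lemma 2 with $b=1$ in $\mathbb R^3$, padded as needed. In both layouts, the displacement of each anchor depends on at most two coordinates of $(x,y)$.

Take as candidates all points

$$a_i+\delta\,U(x,y)_i,\qquad i\in[k],\quad x,y\in\{0,\dots,B\}^K,$$

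rescaled as in Part 4 of the proof of Proposition 2. There are $O(B^2)$ candidates. They can be listed by varying only the coordinates relevant to each anchor.

If there is a multicolored clique, the solution given by (8) uses only candidates and costs at most $T$. If there is none, every choice of centers costs more than $T$, whether or not the centers are candidates. Proposition 2 therefore gives a reduction to the discrete problem of size $O(N^{26})$. The proofs of Theorems 1 and 2 now apply unchanged, with $E=k$ in $\mathbb R^3$ and $E=\sqrt k$ in the plane. ∎
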